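# Undirected $(1+\varepsilon)$-Shortest Paths via Landmark Reduction: Deterministic Small-Space & Massively Parallel Algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

We show how to compute $(1+\varepsilon)$-approximate shortest path trees in undirected weighted graphs deterministically when no processor has more than $n^{\delta}$ memory, for any fixed $\varepsilon,\delta>0$.

We reduce the problem to a constant number of rounds of two local tasks: following paths with a constant number of hops, and finding a few nearest neighbors of a vertex. The reduction yields:

- A polynomial-time algorithm with $O(n^\delta)$ bits of work space. The best previous polynomial-time bound we know of is $n^{1-o(1)}$ bits.
- A massively parallel (MPC) algorithm with $O(\log n)$ rounds and almost-linear total memory. This round complexity is optimal under the one-versus-two-cycles conjecture.

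Two ingredients may be useful elsewhere:

- A landmark-reduction loop that resembles the distance-reduction framework of Rozhoň, Grunau, Haeupler, Zuzic and Li but needs a constant number of iterations instead of a logarithmic number.
- A skeleton lemma which contracts a graph onto an arbitrarily uneven set of landmarks at a loss of only $1+\varepsilon$.

## 1 Introduction

This paper gives a polynomial-time approximation scheme for undirected shortest paths whose work space is an arbitrarily small power of $n$. The same construction determines, under a standard conjecture, the round complexity of the problem in low-memory massively parallel computation with almost-linear total memory. All algorithms are deterministic.

Throughout, $G=(V,E,w)$ is a simple undirected graph with $n$ vertices, $m$ edges and integer weights in $[1,n^{O(1)}]$. A *$(1+\varepsilon)$-SSSP tree* for a source $s$ is a subtree $T$ of $G$ that spans the component of $s$ and satisfies $\operatorname{dist}_T(s,v)\le(1+\varepsilon)\operatorname{dist}_G(s,v)$ there. Unless stated otherwise, $\varepsilon,\delta\in(0,1]$ are fixed, and $O(\cdot)$ may hide a dependence on them, except in exponents.

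**Small-Space Algorithm.** Suppose the input is read-only and the output is write-only. Dijkstra's algorithm runs in polynomial time but stores a label for every vertex. Savitch's recursion [Sav70] uses $O(\log^2 n)$ bits but takes $n^{O(\log n)}$ time. How little space suffices if the time has to stay polynomial?

For undirected *connectivity* the answer is known. Barnes and Ruzzo [BR91] reached $n^\delta$ space in 1991, Nisan [Nis94] reached polylogarithmic space, and Reingold [Rei08] reached logarithmic space.

For *distances*, progress has been much slower. Exact undirected distance is NL-complete, so it is as hard as directed reachability. For that problem, the polynomial-time record is still the $n/2^{\Theta(\sqrt{\log n})}$ space of Barnes, Buss, Ruzzo and Schieber [BBRS98]. Recent work makes most of this memory catalytic [CDK+26] and obtains a sublinear bound for weighted distances [CDS26], but the space remains $n^{1-o(1)}$.

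Approximation is the natural way around this barrier, and Tantau [Tan07] studied the space-bounded approximability of shortest paths. Yet, to our knowledge, no polynomial-time $(1+\varepsilon)$-approximation for general undirected graphs was known even with $n^{0.99}$ space. We prove the analogue of the Barnes–Ruzzo theorem for distances.

**Theorem 1.1 (Deterministic Small-Space SSSP).** *A $(1+\varepsilon)$-SSSP tree can be computed deterministically*

1. *with $O(n^\delta)$ bits of work space in time $n^{O(\delta^{-1}\log(2/(\varepsilon\delta)))}$, for all fixed $\varepsilon,\delta\in(0,1]$, and*
2. *with $O(n^{1-\Omega(1/\log(2/\varepsilon))}\log^2 n)$ bits in time $n^{O(1)}$, where $\varepsilon\in[1/n,1]$ is part of the input and all constants are absolute.*

**Massively Parallel Algorithm.** In the low-memory MPC model [KSV10, GSZ11], the input is spread over machines with $O(n^\delta)$ words each. In one round, a machine sends and receives $O(n^\delta)$ words. In the adaptive variant AMPC [BDE+19], a machine may choose its $O(n^\delta)$ reads adaptively from a shared store written in the previous round.

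For $\delta<1$, it is conjectured that distinguishing one cycle from two cycles takes $\Omega(\log n)$ MPC rounds with polynomial total memory (see [GKU19]). Any finite approximation of single-source distances makes this distinction.

Repeated matrix squaring takes $O(\log n)$ rounds, but needs at least quadratic total memory. Memory-efficient algorithms take polylogarithmically many rounds. These include the hopset-based algorithm of Dinitz and Nazari [DN19] and simulations of the near-linear-work parallel algorithms [Li20, ASZ20, RGH+22]. Faster algorithms are known for unweighted graphs when some machine has near-linear memory [DM24, CDMV26]. We know of no earlier $O(\log n)$-round $(1+\varepsilon)$-approximation with truly subquadratic total memory on sparse graphs.

**Theorem 1.2 (Deterministic Massively Parallel SSSP).** *With $O(n^\delta)$ words per machine, a $(1+\varepsilon)$-SSSP tree can be computed deterministically*

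1. *in $O(\log n)$ MPC rounds with total memory $(m+n)\,n^{o(1)}$,*
2. *in $O(\log D)$ MPC rounds with total memory $O((m+n)n^\delta)$, given $D\ge2$ such that every vertex reachable from $s$ has a shortest path from $s$ with at most $D$ edges, and*
3. *in $O(1)$ AMPC rounds with total memory $O((m+n)n^\delta)$.*

*Limits of the results.* The exponent in Theorem 1.1(1) depends on $\delta$, so we do not obtain polynomial time together with $n^{o(1)}$ space. It also depends on $\varepsilon$. Section 2.3 shows that a fully polynomial version would improve on [BBRS98].

### 1.1 Technical Overview

We first recall a related framework and the landmark ideas that we borrow, and then explain what has to change. Section 2 contains all definitions and proofs.

#### 1.1.1 Background and Prior Work

**Distance Reduction.** Rozhoň, Grunau, Haeupler, Zuzic and Li [RGH+22] resolve a circularity: shortest paths are easy given a suitable clustering, while clustering needs shortest paths. They truncate both problems at a distance threshold. A *cheating node*, joined to all vertices, makes everything beyond the threshold trivial. Structures for one threshold then suffice to solve the problem for a larger one. The result is a local loop on a fixed vertex set, with about $\log n$ iterations. Hopset constructions going back to Cohen [Coh00] also proceed scale by scale.

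**Landmarks.** Many algorithms replace a graph by a *skeleton* on a few landmarks. Ullman and Yannakakis [UY91] join landmarks by paths with boundedly many hops, but their hop bound grows as the landmarks become rarer. Small-space connectivity algorithms [BR91, NSW92] use hierarchies of landmarks without tracking lengths.

The closest work to ours is the subemulator of Andoni, Stein and Zhong [ASZ20]. Their landmarks hit the set of $b$ nearest neighbors of each vertex. Their analysis cuts a path greedily and visits a landmark at every cut, which loses a factor of $8$ per level.

#### 1.1.2 Our New Tools

**Landmark Reduction in Few Iterations.** A small-space algorithm cannot store the output of an iteration. It must recompute that output on demand, which multiplies the running time by a polynomial. So we can afford only constantly many iterations.

We therefore build each level from the previous one, as [RGH+22] do, but with a threshold that varies over the graph. A set $A$ of landmarks plays a role similar to that of the cheating node. When asked for a short path from $x$ to $y$, we may return an equally short path from $x$ to *any* landmark. This task is trivial for $A=V$ and is the original problem for $A=\emptyset$. A similar either-or invariant appears in the analysis of Thorup–Zwick hopsets [TZ06, HP19, EN19].

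One iteration shrinks $A$ by a factor of $n^{1/K}$, so $K$ iterations suffice. It crosses any number of distance scales at once, by a nearest-neighbor search in the skeleton. With so few iterations we can let errors accumulate, and we do not need the oblivious routing and boosting of [RGH+22].

**A Nearly Lossless Skeleton.** Cut a path greedily into segments that the current structure can just traverse. Each segment starts within roughly its own length of a landmark. Visiting all these landmarks loses a constant factor, as in [ASZ20].

We visit only every $\beta$-th one. The segment lengths may differ wildly, but for some offset the detours cost only a $2/\beta$ fraction of the path. This is the shifting technique (see [Bak94]). Consecutive visited landmarks are then $O(\beta)$ steps apart, however rare the landmarks are.

## 2 SSSP via Landmarks: A Short Iterative Reduction Cycle

Figure 1 shows one iteration. Section 2.1 defines its objects, Section 2.2 proves one lemma per arrow, and Section 2.3 implements the loop in each model.

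$$
(M,A)\ \xrightarrow{\text{Lemma 2.6}}\ \text{skeleton } X\ \xrightarrow{\text{Lemma 2.7}}\ \text{lists } N(a)\ \xrightarrow{\text{Lemma 2.8}}\ A'\ \xrightarrow{\text{Lemma 2.9}}\ (M',A')
$$

**Figure 1.** A table that is accurate up to the landmarks $A$ becomes a table that is accurate up to the much smaller set $A'$.

### 2.1 Key Definitions

Vertices are the integers $0,\dots,n-1$, and logarithms are in base two. All matrix products are min-plus products:
$$(FY)(u,v)=\min_z\bigl(F(u,z)+Y(z,v)\bigr).$$
Inequalities between matrices are entrywise. We write $M(x,A)=\min_{a\in A}M(x,a)$, with $\min\emptyset=\infty$.

**Definition 2.1 (Table).** Let $M_0(u,v)$ be $0$ if $u=v$, $w(uv)$ if $uv\in E$, and $\infty$ otherwise. A *table* is a symmetric $V\times V$ matrix $M$ with $\operatorname{dist}_G\le M\le M_0$.

A table has zero diagonal and positive entries elsewhere. Its powers are tables, and $M^{i+1}\le M^i$. Our algorithms never store a full table.

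**Definition 2.2 (Parameters).** Fix a number of iterations $K\ge1$ and a hop limit $D$ that is a power of two. Let $q$ be the smallest power of two greater than $3n^{1/K}$, and set
$$b=q^2\le36\,n^{2/K},\qquad \beta=\lceil4K/\varepsilon\rceil,\qquad t=2\beta+2.$$

The next definition is our counterpart of solving shortest paths up to a distance threshold.

**Definition 2.3 (Accuracy up to $A$).** Let $A\subseteq V$ and $\sigma\ge1$. A table $M$ is *$\sigma$-accurate up to $A$* if, for all $x,y\in V$ and every $x$–$y$ walk $P$ in $G$ with at most $D$ edges,
$$\min\{M(x,y),\,M(x,A)\}\le\sigma\,w(P).$$

For a matrix $Y$, order the finite entries of each row by value, breaking ties by column. Let $\operatorname{top}(Y)$ keep the first $b$ finite entries of each row, or all of them if there are fewer. All other entries become $\infty$.

**Definition 2.4 (Skeleton, Lists and Shortcuts).** Given a table $M$ and a set $A\subseteq V$, define the following.

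1. Let $Q=M^t$. The *skeleton* $X$ is the restriction of $Q$ to $A\times A$, also viewed as a weighted graph on $A$.
2. For $a\in A$, the *list* $N(a)$ is the set of columns kept in row $a$ of $\operatorname{top}(X^D)$. It is *full* if $|N(a)|=b$. Note that $a\in N(a)$.
3. The $V\times V$ *shortcut matrix* $S$ has zero diagonal. For $a,a'\in A$ with $a'\in N(a)$ or $a\in N(a')$, let $S(a,a')=X^D(a,a')$. All other entries are $\infty$.
4. The *next table* is $M'=QSQ$.

Both $Q$ and $S$ are symmetric, have zero diagonal and are at least $\operatorname{dist}_G$. Hence $M'$ is a table and $M'\le Q$.

### 2.2 Formal Statements Corresponding to Figure 1

We begin with the effect of a whole iteration. Write $\sigma'=(1+2/\beta)\sigma$.

**Lemma 2.5 (Main Lemma).** *Let $M$ be $\sigma$-accurate up to $A$. There is a set $A'\subseteq A$ with $|A'|\le3|A|/q$ such that $M'$ is $\sigma'$-accurate up to $A'$. Whether $a\in A$ belongs to $A'$ is determined by $a$, its list $N(a)$, and one common seed from a set of $O(b^3\log^3n)$ seeds.*

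The four lemmas below prove this and show how to compute the lists. The first says that the skeleton is accurate at all distances, even though $M$ is accurate only locally.

**Lemma 2.6 (Skeleton).** *Let $M$ be $\sigma$-accurate up to $A$, and let $P$ be an $x$–$y$ walk with at most $D$ edges. Then either $Q(x,y)\le\sigma'w(P)$, or there are $a,a'\in A$ with*
$$Q(x,a)+X^D(a,a')+Q(a',y)\le\sigma'w(P).$$

*Proof.* Write $P=(v_0,\dots,v_r)$, and let $\ell(i,j)$ be the weight of the subwalk between positions $i\le j$. Call $(i,j)$ *good* if $M(v_i,v_j)\le\sigma\ell(i,j)$. Every pair $(i,i)$ is good.

Set $c_0=0$. Given $c_{j-1}$, let $c_j$ be the least larger index for which $(c_{j-1},c_j)$ is not good, and stop if there is none. This gives $c_0<\dots<c_p$ with $p\le D$. Put $z_j=v_{c_j}$ and $\ell_j=\ell(c_{j-1},c_j)$. We have three facts.

1. For $1\le j\le p$, we have $M^2(z_{j-1},z_j)\le\sigma\ell_j$. Indeed, $(c_{j-1},c_j-1)$ is good, and $M\le M_0$ covers the remaining edge.
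2. For $1\le j\le p$, some $a_j\in A$ has $M(z_{j-1},a_j)\le\sigma\ell_j$. This follows from accuracy, because $(c_{j-1},c_j)$ is not good. By symmetry, also $M(a_j,z_{j-1})\le\sigma\ell_j$.
3. We have $M(z_p,y)\le\sigma\ell(c_p,r)$, because the process stopped.

Call the use of one entry of $M$ a *step*. Facts 1 and 3 give a route $x=z_0,z_1,\dots,z_p,y$ of cost at most $\sigma w(P)$. It uses two steps for each of the $p$ segments, and one final step.

If $p<\beta$, this route has at most $t$ steps, so $Q(x,y)\le\sigma w(P)$.

Otherwise, split $\{1,\dots,p\}$ into its $\beta$ nonempty residue classes modulo $\beta$. Some class $J$ satisfies $\sum_{j\in J}\ell_j\le w(P)/\beta$. For each $j\in J$, insert the detour $z_{j-1},a_j,z_{j-1}$ just before segment $j$. By Fact 2, the new route costs at most
$$\sigma w(P)+2\sigma w(P)/\beta=\sigma'w(P).$$

Cut the route at the inserted landmarks. The pieces are as follows.

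- The first has at most $\beta-1$ segments and one detour step.
- Each middle piece has $\beta$ segments and two detour steps.
- The last has one detour step, at most $\beta$ segments, and the final step.

So every piece has at most $t=2\beta+2$ steps, and its cost is at least the entry of $Q$ for its endpoints. There are $|J|-1\le D$ middle pieces, and their endpoints lie in $A$. Taking $a$ and $a'$ to be the first and last inserted landmarks proves the claim. ∎

Next we show that the lists can be found while remembering only $b$ entries per row. Such truncation rules are standard (see, e.g., [CDKL19]). We include proofs to account for ties.

**Lemma 2.7 (Lists).**

1. *For all matrices $F,Y$ of compatible sizes, $\operatorname{top}(FY)=\operatorname{top}(F\operatorname{top}(Y))$.*
2. *If $Y$ is square with zero diagonal and positive entries elsewhere, then $\operatorname{top}(Y^2)=\operatorname{top}(\operatorname{top}(Y)^2)$.*
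3. *If $D\ge b$, then $\operatorname{top}(X^D)=\operatorname{top}(X^b)=\operatorname{top}(\operatorname{dist}_X)$. In this case, Dijkstra's algorithm from $a$, with ties broken by vertex number and stopped after $b$ vertices, finds $N(a)$ and its distances. It may be run on either $X$ or the directed graph $\operatorname{top}(X)$.*

*Proof.* Truncation only increases entries. For (1) and (2), it therefore suffices to show that each entry kept on the left is also attained by the product on the right.

(1) Suppose $(u,a)$ is kept in $FY$ and is attained through $v$. Every column that precedes $a$ in row $v$ of $Y$ also precedes $a$ in row $u$ of $FY$. There are fewer than $b$ such columns, so $(v,a)$ is kept in $Y$.

(2) Suppose $(u,a)$ is kept in $Y^2$ and is attained through $v$. As in (1), $(v,a)$ is kept in $Y$. Either $v=a$, or $Y(u,v)<Y^2(u,a)$. Since $Y^2\le Y$, in both cases every column that precedes $v$ in row $u$ of $Y$ precedes $a$ in row $u$ of $Y^2$. So $(u,v)$ is kept as well.

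(3) Suppose $(a,a')$ is kept in $\operatorname{dist}_X$. All other vertices on a shortest $a$–$a'$ path are strictly closer to $a$, so the path has fewer than $b$ edges. Thus $X^b$ and $X^D$ agree with $\operatorname{dist}_X$ on the kept entries and are no smaller elsewhere. This gives the equalities.

Now suppose Dijkstra's algorithm has settled an initial part of $N(a)$ with correct labels, and let $a'$ be the next member. Its predecessor $z$ on a shortest path is strictly closer to $a$, so $z$ is settled. The entry $(z,a')$ is kept in $X$, since otherwise $b$ vertices would precede $a'$ in row $a$ of $\operatorname{dist}_X$. Hence $a'$ has the correct tentative label. No label is too small, so $a'$ is settled next. ∎

The new landmarks are a hitting set for the full lists, chosen with a standard almost pairwise independent hash family.

**Lemma 2.8 (Fewer Landmarks).** *There is a set $A'\subseteq A$ with $|A'|\le3|A|/q$ that meets every full list and is specified by a seed as in Lemma 2.5.*

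*Proof.* Let $\mathbb F$ be the smallest field of characteristic two with $|\mathbb F|\ge b\lceil\log n\rceil$. View the bits of a vertex $v$ as the coefficients of a polynomial $f_v$ of degree less than $\lceil\log n\rceil$. A seed is a triple $(\xi,\alpha,\gamma)\in\mathbb F^3$. It *marks* $v$ if the first $\log q$ bits of $\alpha f_v(\xi)+\gamma$ are zero.

Let $A'$ consist of the marked vertices of $A$, together with every $a\in A$ whose list is full and has no marked vertex. Since $a\in N(a)$, the set $A'$ meets every full list.

Choose the seed uniformly. Each vertex is marked with probability $1/q$. For $u\ne v$, we have $f_u(\xi)=f_v(\xi)$ with probability at most $1/b$. For any other value of $\xi$, the two marks are independent. Their covariance is therefore at most $1/(bq)$.

The number of marks in a full list thus has mean $b/q=q$ and variance at most $q+b^2/(bq)=2q$. By Chebyshev's inequality, it is zero with probability at most $2/q$. Hence $\mathbb E|A'|\le3|A|/q$, and a seed that minimizes $|A'|$ works. ∎

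**Lemma 2.9 (Closing the Cycle).** *If $M$ is $\sigma$-accurate up to $A$ and $A'$ meets every full list, then $M'$ is $\sigma'$-accurate up to $A'$.*

*Proof.* Apply Lemma 2.6 to an $x$–$y$ walk $P$ with at most $D$ edges. In its first case we are done, since $M'\le Q$. Otherwise let $a,a'$ be the landmarks it provides.

If $a'\in N(a)$, then
$$M'(x,y)\le Q(x,a)+S(a,a')+Q(a',y)\le\sigma'w(P).$$

If $a'\notin N(a)$, then $N(a)$ is full, because $X^D(a,a')$ is finite. Pick $z\in N(a)\cap A'$. Then $S(a,z)\le X^D(a,a')$, so
$$M'(x,A')\le Q(x,a)+S(a,z)\le\sigma'w(P).\qquad∎$$

Lemmas 2.8 and 2.9 together prove Lemma 2.5.

### 2.3 Main Theorems

The table $M_0$ is $1$-accurate up to $A_0=V$. Apply Lemma 2.5 repeatedly to obtain $(M_1,A_1),\dots,(M_K,A_K)$. Write $Q_k,X_k,S_k$ for the matrices built from $(M_k,A_k)$.

**Theorem 2.10 (Landmark Reduction gives Distances).**

1. *For every $x$–$y$ walk $P$ with at most $D$ edges, $\operatorname{dist}_G(x,y)\le M_K(x,y)\le(1+\varepsilon)w(P)$.*
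2. *The table $M_k$ is a product of $h_k\le(2t+1)^k$ factors from $M_0,S_0,\dots,S_{k-1}$, where $h_0=1$ and $h_{k+1}=2th_k+1$.*
3. *Every finite entry $M_k(x,y)$ is the weight of an $x$–$y$ walk in $G$ with at most $(t(b+2))^k$ edges.*

*Proof.* We have $|A_K|\le n(3/q)^K<1$, so $A_K=\emptyset$. Also $(1+2/\beta)^K\le e^{\varepsilon/2}\le1+\varepsilon$. This proves (1). The identity $M_{k+1}=M_k^tS_kM_k^t$ gives (2). By Lemma 2.7(3), a finite entry of $S_k$ is the weight of a walk with at most $b$ edges in $X_k$. Now (3) follows by induction. ∎

In every parameter setting below, $(t(b+2))^K=n^{O(1)}$. All numbers therefore fit in words of $O(\log n)$ bits.

To turn walks into a tree, we use a device familiar from path-reporting hopsets [EM21]. In a multigraph with positive weights, an *offer* to $v$ is an edge $e=uv$ together with a value $\lambda$. Given a set of offers, let $L(s)=0$, and for $v\ne s$ let $L(v)$ be the least value offered to $v$. The set is *consistent* if every offer satisfies $\lambda\ge L(u)+w(e)$. For example, the nonempty prefixes of any family of walks from $s$ give consistent offers: each prefix offers its last edge and its weight.

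**Lemma 2.11 (Walks give Trees).** *From a consistent set of offers, keep one cheapest offer to each $v\ne s$ that has an offer. The kept offers are consistent. Their edges form a tree rooted at $s$, in which $v$ is at distance at most $L(v)$ from $s$.*

*Proof.* The function $L$ is unchanged, so consistency is preserved. If $v$ keeps the edge $e=uv$, then $L(u)+w(e)\le L(v)$. Thus $L$ strictly decreases along parent pointers, and these can end only at $s$. Summing the inequalities gives the distance bound. ∎

We can now prove the small-space result.

**Proof of Theorem 1.1.** Let $D\ge\max(n,b)$, so that Theorem 2.10(1) covers all shortest paths and Lemma 2.7(3) applies.

*Part 1.* Take $K=\lceil9/\delta\rceil$. A *level-$k$ query* asks for an entry of $M_k$ or for membership in $A_k$. Level-$0$ queries are answered from the input. Given level-$k$ queries, we compute the following.

- **An entry of $Q_k$.** Use the recursion
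$$M_k^i(u,v)=\min_z\bigl(M_k^{\lceil i/2\rceil}(u,z)+M_k^{\lfloor i/2\rfloor}(z,v)\bigr).$$
This takes at most $(2n)^{\lceil\log t\rceil}$ queries and $O(\log t)$ extra words.
- **A list $N(a)$.** Run Dijkstra's algorithm on $X_k$, storing only the settled vertices with their labels and predecessors. To find the next vertex, scan all pairs of a settled vertex and an unsettled vertex of $A_k$. This takes $O(b^2n)$ entries of $Q_k$ and membership queries, and $O(b)$ extra words.
- **An entry of $S_k$.** Test whether both vertices lie in $A_k$, and compute their lists.
- **An entry of $M_{k+1}=Q_kS_kQ_k$.** Try all $n^2$ pairs of intermediate vertices.
- **Membership in $A_{k+1}$.** Test membership in $A_k$, compute one list, and evaluate the marks of the stored seed.

The seeds are fixed in the order $k=0,\dots,K-1$. For each candidate seed we count $|A_{k+1}|$ by $n$ membership tests, and we store the best seed. The field $\mathbb F$ is constructed by exhaustive search in logarithmic space.

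Each level multiplies the query time by $n^{O(\log t)}$ and adds $O(b+\log t)$ words to the stack. So the time is $n^{O(K\log t)}$, and the space is $O(n^{2/K}\log n)=O(n^\delta)$ bits. Since $t=O(K/\varepsilon)$, these are the claimed bounds.

To print a walk of weight $M_K(s,v)$, recompute the minimizing intermediate vertices and print the pieces recursively, in order. For an entry of $S_k$, the stored predecessors give a sequence of at most $b$ landmarks. We reverse this sequence if necessary, using the symmetry of $Q_k$. The recursion has polynomially many calls and again stores $O(b+\log t)$ words per level.

Finally, apply Lemma 2.11 to the prefixes of these walks, one walk for each reachable $v$. To find the parent of a vertex, regenerate all the walks and remember only the cheapest offer to that vertex. This costs a polynomial factor in time and $O(1)$ extra words.

*Part 2.* Take $K=3$, and change only the evaluation of the powers $M_k^i$ for $i\le t$. We use the blocked recursion of [BBRS98]. Let $r=\lceil\log t\rceil$, and split $V$ into $p=\lceil n^{1/r}\rceil$ blocks of nearly equal size.

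A call receives an exponent $i$, two blocks $I,J$, and a vector $f$ on $I$. It returns the vector
$$v\mapsto\min_{u\in I}\bigl(f(u)+M_k^i(u,v)\bigr)\qquad(v\in J).$$
For $i=1$ this is computed directly. For $i>1$, try each of the $p$ middle blocks, make two successive calls with exponents $\lceil i/2\rceil$ and $\lfloor i/2\rfloor$, and keep the entrywise minimum. A single entry in row $u$ is obtained by taking $f$ to be $0$ at $u$ and $\infty$ elsewhere.

This uses at most $(2p)^rn^2\le4t^2n^3$ queries and $O(rn^{1-1/r})$ words. There are three levels and $t=O(n)$, so the total time is a fixed polynomial. Moreover $5\le r=O(\log(2/\varepsilon))$ and $b=O(n^{2/3})$. The space is therefore $O(n^{1-1/r}\log^2n)$ bits. ∎

The parallel result uses one known fact: with $n^{\Omega(1)}$ words per machine, polynomially many records can be sorted, and their prefix sums under an associative operation computed, deterministically in $O(1)$ MPC rounds with linear total memory [Goo99, GSZ11]. In $O(1)$ rounds we can therefore group records by a key, keep the smallest records of each group, and send a value to all members of a group. AMPC can simulate MPC [BDE+19].

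**Proof of Theorem 1.2.** In all three parts we will have $K\ge9/\delta$ and $(2t+1)^K\le\log n$ for large $n$.

We store the finite entries of $M_0$ and of each $S_k$. Each of these matrices has $O(m+nb)$ finite entries. Let $H_k$ be the multigraph formed by $G$ and the finite off-diagonal entries of $S_0,\dots,S_{k-1}$. Iteration $k$ has three steps.

*Step 1: the truncated skeleton.* By Theorem 2.10(2), $Q_k$ is a product of $th_k$ stored matrices. Start with the $V\times A_k$ matrix that is $0$ at the entries $(a,a)$ and $\infty$ elsewhere. Multiply it from the left by these factors, one at a time, and apply $\operatorname{top}$ after each product. By Lemma 2.7(1), the rows indexed by $A_k$ then form $\operatorname{top}(X_k)$.

For one product, pair each stored entry $(u,v)$ with the at most $b$ current entries of row $v$. Keep the minimum for each resulting position, and then the first $b$ positions of each row. This takes $O(1)$ rounds and $O((m+nb)b)$ records.

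*Step 2: the lists.* Square and truncate $\log\min(D,b)$ times. By Lemma 2.7(2) and (3), the result is $\operatorname{top}(X_k^D)$. This gives the lists and $S_k$. Each squaring takes $O(1)$ rounds and $O(nb^2)$ records.

*Step 3: the landmarks.* Make one copy of every list for every seed. Count $|A_{k+1}|$ for all seeds in parallel and choose the best. This takes $O(1)$ rounds and $O(nb^4\log^3n)$ words.

Every record in Steps 1 and 2 carries a walk in $H_k$ that attains its value. Such a walk has at most $bth_k\le b\log n\le n^{\delta/2}$ edges, so these longer records can still be sorted in $O(1)$ rounds.

*The tree.* After the last iteration, compute column $s$ of $M_K$ by $h_K$ products as in Step 1. For each reachable $v$, this gives a walk from $s$ in $H_K$ with at most $h_K$ edges and weight $M_K(s,v)$. Form the offers given by the prefixes of these walks.

For $k=K-1,\dots,0$, keep one cheapest offer at each vertex. Then replace each offer along an edge of $S_k$ by offers along its stored walk in $H_k$. The last new offer has the old value, and each earlier one is smaller by the weight of the remaining part of the walk. This preserves consistency and does not increase $L$. At the end, all offers use edges of $G$. Lemma 2.11 then gives a tree $T$ with $\operatorname{dist}_T(s,v)\le M_K(s,v)$ for every reachable $v$.

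*Total cost.* Since $\sum_{k<K}th_k\le h_K$, the number of rounds is
$$O\bigl((2t+1)^K+K\log\min(D,b)\bigr).$$
The total memory is $O((m+n)b^4\log^3n)$, which is $O((m+n)n^{8/K}\log^3n)$. It remains to choose the parameters.

*Part 1.* Take $D\ge\max(n,b)$ and $K=\lfloor\log\log n/(2\log\log\log n)\rfloor$. For large $n$ we have $2t+1\le(\log\log n)^2$, so $(2t+1)^K\le\log n$. Also $K\log b\le2\log n+O(K)$. This gives $O(\log n)$ rounds. The total memory is $(m+n)n^{o(1)}$ because $K$ tends to infinity.

*Part 2.* Take $K=\lceil9/\delta\rceil$, and round the given $D$ up to a power of two. Then $(2t+1)^K=O(1)$.

*Part 3.* Take $K=\lceil9/\delta\rceil$ and $D\ge\max(n,b)$. Only Step 2 needs more than constantly many rounds. Instead of squaring, write $\operatorname{top}(X_k)$ to the shared store, and run Dijkstra's algorithm on it from each landmark until $b$ vertices are settled or none is left. By Lemma 2.7(3), this finds the lists. The stored walks of $\operatorname{top}(X_k)$ have constant length. Each search therefore reads and writes $O(b^2)=O(n^\delta)$ words, and all searches fit into one adaptive round. ∎

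We close with a conditional statement explaining why the exponent in Theorem 1.1(1) depends on $\varepsilon$. It uses the standard layering reduction.

**Theorem 2.12.** *Suppose that, for some $\delta<1/2$, undirected distances can be $(1+\varepsilon)$-approximated in time $\operatorname{poly}(n/\varepsilon)$ with $O(n^\delta)$ bits, uniformly for all $\varepsilon\in[1/n,1]$. Then directed reachability can be decided in polynomial time with $O(n^{2\delta})$ bits.*

*Proof.* Given a digraph on a set $U$ of $n$ vertices, consider the undirected unweighted graph on $U\times\{0,\dots,n\}$ that joins $(u,i)$ to $(v,i+1)$ whenever $u=v$ or $uv$ is an arc. Its edges can be generated on demand in logarithmic space.

If $x$ reaches $y$, the distance from $(x,0)$ to $(y,n)$ is $n$. Otherwise every path between them takes a backward step, so the distance is at least $n+2$. A $(1+1/n)$-approximation separates the two cases. ∎
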